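\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Non-uniqueness of homogeneous statistical solutions to the unforced two-dimensional Navier--Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Navier--Stokes equation in the plane, without external force, has two different spatially homogeneous statistical solutions with the same initial law. The initial velocity is smooth, all its derivatives have finite moments of all orders, and both solutions satisfy the energy equality.
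\end{abstract}

\section{Introduction}

This paper is about uniqueness in the statistical theory of \emph{homogeneous} turbulence.

Take a random velocity field on the whole space whose law is invariant under translations and whose mean energy per unit volume is finite, and let it evolve by the Navier--Stokes equation. We want to know whether its law at later times is determined by its initial law.

The statistical formulation goes back to Hopf \cite{Hopf} and Foias \cite{Foias}. Homogeneous statistical solutions were constructed by Vishik and Fursikov, see \cite{VF}, and by Foias and Temam \cite{FT}, as limits of periodic solutions whose period goes to infinity. We also mention \cite{DFK} for isotropic solutions and \cite{Basson} for the local energy inequality. These constructions rely on compactness and do not give uniqueness, even in dimension two.

In dimension two one could expect uniqueness. Each periodic problem is globally well-posed, and so is the problem in the plane for bounded data, see \cite{GMS,Zelik}. But a homogeneous random field is in general unbounded, and Ladyzhenskaya's inequality has no counterpart for expectations. To our knowledge, the question had remained open. We answer it in the negative.

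The initial datum is made of radial vortices with zero circulation, arranged in infinitely many levels. Higher levels are faster and sparser. As long as such a vortex stays radial, it creates almost no velocity far from its centre, and this gives a first solution in which the vortices essentially ignore each other for short times. But the vortices are unstable. When one of them loses its symmetry, it creates through the pressure a weak strain that destabilizes the vortices of the level below. In the second solution, this process comes down from infinitely high levels.

The main difficulty is that, without a force, we have almost no control on a vortex once its instability has saturated. Its later motion might cancel the strain it has sent. We rule this out by complex analysis. The response of a lower vortex is a holomorphic function of its growth rate and of its position, and we show that this function is very small only at few points.

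Unstable vortices were used to prove non-uniqueness for forced equations by M.~M.~Vishik \cite{Vishik} and by Albritton, Bru\'e and Colombo \cite{ABC}. A cascade coming from arbitrarily small scales appears in the work of Coiculescu and Palasek \cite{CP} on data in a critical space. Our vortex is a smoothed version of the shielded vortex studied by Flierl \cite{Flierl}, and the idea of smoothing a piecewise constant unstable vortex is in \cite{CFMS}. To avoid losing derivatives, we estimate the vorticity by the velocity, as in \cite{BGS,Lin}.

The first part of the paper studies one vortex in a weak external field. The second part builds the random datum and follows the instability from one level to the next.

\subsection{Framework and results}

We consider, on $\R^2$,
\begin{equation}\label{NS}
\partial_t u+u\cdot\nabla u+\nabla p=\Delta u,\qquad \dv u=0 .
\end{equation}

\begin{definition}\label{def:sol}
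A \emph{homogeneous solution} on $[0,T]$ is a random pair $(u,p)$, with $u$ continuous on $[0,T]\times\R^2$, whose law is invariant under space translations, which almost surely solves \eqref{NS} in the sense of distributions, and such that for all $q\in[1,\infty)$,
\[
\sup_{t\le T}\E|u(t,0)|^q+\E\int_0^T\!\!\int_{|x|\le1}\big(|\nabla u|^q+|p|^q+|\nabla p|^q+|\nabla^2u|^2\big)<\infty .
\]
\end{definition}

\begin{remark}
This is more than is usually required of a homogeneous statistical solution. The regularity gives the local energy equality. The divergence terms have zero expectation by homogeneity, so
\[
\E|u(t,0)|^2+2\int_0^t\E|\nabla u(s,0)|^2ds=\E|u(0,0)|^2 .
\]
Since the pressure is homogeneous too, solutions such as $u=c(t)$, $p=-c'(t)\cdot x$ are excluded.
\end{remark}

\begin{theorem}\label{th:main}
Let $T>0$. There exists a smooth divergence-free random field $u_0$ on $\R^2$, whose law is invariant under translations and rotations, such that
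\[
\E|\nabla^iu_0(0)|^q<\infty\qquad\text{for all } i\ge0,\ 1\le q<\infty,
\]
and there exist two homogeneous solutions $(u^-,p^-)$ and $(u^+,p^+)$ on $[0,T]$ with the following properties.
\begin{enumerate}
\item Both $u^-(0)$ and $u^+(0)$ have the law of $u_0$.
\item There are arbitrarily small $t>0$ such that $u^-(t)$ and $u^+(t)$ have different laws.
\end{enumerate}
Both solutions are limits in law of randomly translated and rotated smooth periodic solutions whose periods go to infinity.
\end{theorem}

\begin{remark}
Uniqueness thus fails for the laws at fixed times, which are the unknowns of Hopf's equation. Coupling the two solutions conditionally on their initial value shows that pathwise uniqueness fails with positive probability.
\end{remark}

\begin{remark}
The datum we build has no exponential moment. The theorem says nothing about Gaussian data.
\end{remark}

\subsection{Notations}

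We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$. The constants $C,c>0$ may change from line to line. They depend only on the fixed profiles $\chi$, $\Gamma$ and $v_0$ introduced below. The function $\chi$ is smooth and radial, takes values in $[0,1]$, equals $1$ on $B(0,1/2)$ and is supported in $B(0,1)$.

We identify $\R^2$ with $\C$ and write $\partial,\bar\partial$ for the complex derivatives. For a vector field $u$ and a symmetric matrix $R$, we set
\[
u^c=u_1+iu_2,\qquad u^*=u_1-iu_2,\qquad R^c=R_{11}-R_{22}+2iR_{12},
\]
so that $(u\otimes u)^c=(u^c)^2$. For $\sigma\in\C$, the strain $S_\sigma$ is the real linear vector field such that $S_\sigma^*(z)=\sigma z$. We write $K$ for the Biot--Savart kernel, so $K^*(z)=1/(2\pi iz)$.

If $\dv u=0$ and $\omega=\curl u$, then $\partial u^c=i\omega/2$ and $\bar\partial u^*=-i\omega/2$. Hence, for a test function $\phi$,
\begin{equation}\label{stress}
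\int\omega\,u\cdot\nabla\phi=i\int\big((u^c)^2\partial^2\phi-(u^*)^2\bar\partial^2\phi\big).
\end{equation}

Finally, $H$ is the Hilbert space of the distributions $\theta=\curl v$ with $v\in L^2(\R^2)$ and $\dv v=0$, with norm $\|\theta\|_H=\|v\|_2$. We write $v=K*\theta$. We have $\|\dv G\|_H\le\|G\|_2$.

\section{Response of one vortex to a weak strain}

\subsection{An unstable vortex}

Let $\Gamma\in C_c^\infty(\R^2)$ be radial with zero mean. Then $V=K*\Gamma$ is smooth and compactly supported. The Euler equation linearized at $\Gamma$ has the generator
\[
\mathcal L\theta=-V\cdot\nabla\theta-(K*\theta)\cdot\nabla\Gamma .
\]

\begin{proposition}\label{prop:spec}
One can choose $\Gamma$ such that $\mathcal L$ has a simple eigenvalue $\Lambda$ with $\gamma:=\frac12\re\Lambda>0$ and the following holds. Let $\theta\mapsto a(\theta)\theta_*$ be the associated spectral projection. For real $\theta\in H$, write $\theta=2\re(a(\theta)\theta_*)+\theta^s$ and $v=K*\theta$. There exist $c_1,c_2\in\C\setminus\{0\}$ such that
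\begin{gather}
\|e^{\tau\mathcal L}\theta^s\|_H\lesssim e^{\gamma\tau/2}\|\theta\|_H\qquad(\tau\ge0),\label{stable}\\
a(-S_\sigma\cdot\nabla\Gamma)=c_1\sigma,\label{receive}\\
2\int V^cv^c=c_2\overline{a(\theta)}+O(\|\theta^s\|_H).\label{emit}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Reduction to eigenvalues.} The flow of $V$ rotates the circle of radius $r$ with angular speed $\Theta(r)=r^{-2}\int_0^r\Gamma(s)s\,ds$. Its gradient is $O(1+|\tau|)$, so by duality $-V\cdot\nabla$ generates a group on $H$ of norm $O(1+|\tau|)$. The second term of $\mathcal L$ maps $H$ boundedly to the $L^2$ functions with zero mean supported in a fixed ball. It is therefore compact on $H$.

A compact perturbation of the generator does not change the essential growth bound. Hence, for every $w>0$, the spectrum of $\mathcal L$ in $\{\re\lambda\ge w\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(e^{w\tau})$ on the complementary spectral subspace, see \cite[Sections IV.2 and V.3]{EN}.

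Applying the resolvent of $-V\cdot\nabla$ shows that the corresponding generalized eigenfunctions are products of $\Gamma'(r)$ with $L^2$ functions. The generalized eigenspaces split into angular modes. The mode $0$ is annihilated by $\mathcal L$, and negative modes are conjugate to positive ones. For $l\ge1$, write $\theta=-r^{-1}\Gamma'(r)\zeta(r)e^{il\varphi}$. The Green function of the Laplacian in this mode shows that $\mathcal L$ acts on $\zeta\in L^2(|\Gamma'|dr)$ as $-iT_l$, where
\[
T_l\zeta(r)=l\Theta(r)\zeta(r)+\frac12\int_0^\infty\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^l\zeta(s)\Gamma'(s)\,ds .
\]
This formula also shows that the eigenfunctions of $T_l$ for non-real eigenvalues are smooth.

\emph{Choice of $\Gamma$.} Let $\psi\ge0$ be smooth, supported in $[-1,1]$, with integral $1$, and set $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$. We take
\[
\Gamma'(r)=-\psi_\delta(r-1)+\xi_\delta\,\psi_\delta(r-\sqrt3),
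\]
where $\xi_\delta$ is such that $\int r^2\Gamma'dr=0$. Then $\Gamma$ has zero mean, and $\xi_\delta\to1/3$ as $\delta\to0$.

In each of the two layers, $\Gamma'$ has a constant sign. Thus the two diagonal blocks of $T_l$ are self-adjoint, while for small $\delta$ the off-diagonal blocks have norm $O((3/4)^l)$. The spectrum of $T_l$ is therefore within $O((3/4)^l)$ of the real axis, uniformly in $\delta$.

Now fix $l$ and rescale each layer to $[-1,1]$. Then $T_l$ acts on the fixed space $L^2(\psi)^2$ and converges in norm as $\delta\to0$. On functions with zero mean in each layer, the limit acts by the real scalars $l/3$ and $0$. On functions that are constant in each layer, it acts by the matrix
\[
\frac12\begin{pmatrix}\frac{2l}3-1&3^{-1-l/2}\\[2pt]-3^{-l/2}&\frac13\end{pmatrix}.
\]
Its discriminant is $(l-2)^2/9-3^{-1-l}$, which is negative only for $l=2$. For $l=2$, the eigenvalue in the upper half-plane is $\frac16+\frac i{6\sqrt3}$, with eigenvector $(1,i\sqrt3)$.

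For $\delta$ small, we deduce that $\mathcal L$ has a simple eigenvalue $\Lambda$ close to $\frac1{6\sqrt3}-\frac i6$, and that all its eigenvalues other than $\Lambda,\bar\Lambda$ have real part less than $\gamma/2$. This gives \eqref{stable}. Moreover, the eigenfunction $\zeta_*$ of $T_2$ satisfies
\begin{equation}\label{quad}
\int\zeta_*r^2\Gamma'dr\ne0,
\end{equation}
since after normalization this integral converges to $-1+i\sqrt3$. We fix such a $\delta$.

\emph{The two couplings.} The stream function of $S_\sigma$ is $\re(i\sigma z^2/2)$. So the mode $2$ of $-S_\sigma\cdot\nabla\Gamma$ corresponds to $\zeta=\sigma r^2/2$. The operator $T_2$ is symmetric for the bilinear form $\int\zeta\tilde\zeta\,\Gamma'dr$, so on this mode $a$ is a non-zero multiple of $\zeta\mapsto\int\zeta\zeta_*\Gamma'dr$. Thus \eqref{receive} follows from \eqref{quad}.

Polarizing \eqref{stress}, with $\phi=z^2$ on the relevant supports, gives $\int z^2\mathcal L\theta=4i\int V^cv^c$ for $\theta\in C_c^\infty$ with zero mean. The left-hand side vanishes for $\theta=\theta_*$. By \eqref{quad}, it does not vanish for $\theta=\overline{\theta_*}$. This gives \eqref{emit}.
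\end{proof}

By density, we fix a real divergence-free field $v_0\in C_c^\infty$ such that $\theta_0=\curl v_0$ satisfies $|a(\theta_0)|=1$.

\subsection{Growth of the perturbation}

Let $n$ be a large integer, $\frac12e^{-n}\le\nu\le e^{-n}$, $\beta>0$, $\epsilon\in\{0,1\}$ and $\tau_1\le n^2$. We consider a real smooth function $\Omega(\tau,y)$, compactly supported in $y$ and with zero mean, that solves on $[0,\tau_1]$
\begin{equation}\label{one}
\partial_\tau\Omega+(K*\Omega+b)\cdot\nabla\Omega=\nu\Delta\Omega+\dv G,\qquad\Omega(0)=\Gamma+\epsilon\beta\theta_0 .
\end{equation}
We assume that $\dv b=0$ and that, for some $\sigma(\tau)\in\C$ with $|\sigma|\le\beta$,
\begin{equation}\label{hyp}
|b|\le\min(\nu,\beta|y|),\qquad|b-S_\sigma|\le\nu\beta|y|^2,\qquad\|G\|_2+\|G\|_4\le\nu\beta .
\end{equation}
We set $\Gamma_\tau=e^{\nu\tau\Delta}\Gamma$, $V_\tau=K*\Gamma_\tau$ and
\[
Q(\tau)=\int\big((K*\Omega(\tau))^c\big)^2dy .
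\]
This quantity vanishes for radial vortices. It will determine the pressure far from the vortex.

\begin{definition}\label{def:front}
Extend $Q$ by $0$ to negative times. We say that $Q$ has an \emph{$n$-front} if there exist $\tau_*\in[1,\tau_1]$ and $\eta\in\C$, with $|\eta|\ge n^{-2}$, such that
\[
|Q(\tau)-\eta e^{\bar\Lambda(\tau-\tau_*)}|\le n^{-1/2}|\eta|e^{\gamma(\tau-\tau_*)}\qquad\text{for all }\tau\le\tau_* .
\]
\end{definition}

\begin{proposition}\label{prop:one}
For $n$ large enough, the following holds.
\begin{enumerate}
\item If $\beta e^{4\gamma\tau_1}\le e^{-n}$, then $\|K*\Omega(\tau)-V_\tau\|_\infty\lesssim\beta e^{4\gamma\tau}$ on $[0,\tau_1]$.
\item Assume that $e^{-\gamma\tau_1}\le\beta\le e^{-n}$ and that for some $\tau'\in[n,\tau_1]$,
\begin{equation}\label{trigger}
\Big|\epsilon\beta a(\theta_0)+c_1\int_0^{\tau'}e^{-\Lambda\tau}\sigma(\tau)d\tau\Big|\ge\beta e^{-n/\ln n}.
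\end{equation}
Then $Q$ has an $n$-front.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\theta=\Omega-\Gamma_\tau$, $v=K*\theta$ and
\[
Y(\tau)=\sup_{0\le s\le\tau}e^{\gamma(\tau-s)}\big(\|v(s)\|_2+\beta\big).
\]
The function $e^{-\gamma\tau}Y(\tau)$ is nondecreasing, so $\int_0^\tau Y\lesssim Y(\tau)$. We have
\[
\partial_\tau\theta+(V_\tau+v+b)\cdot\nabla\theta-\nu\Delta\theta=-(v+b)\cdot\nabla\Gamma_\tau+\dv G .
\]
We multiply by $\theta$ and by $\theta^3$, and use the dissipation to absorb the derivative in $\dv G$. This gives
\begin{align*}
\frac d{d\tau}\|\theta\|_2^2+\nu\|\nabla\theta\|_2^2&\le C(\|v\|_2+\beta)\|\theta\|_2+C\beta^2,\\
\frac d{d\tau}\|\theta\|_4^2&\le C(\|v\|_4+\beta)\|\theta\|_4+C\beta^2 .
\end{align*}
Since $\|v\|_4\lesssim\|v\|_2+\|\theta\|_2$ and $\|v\|_\infty\lesssim\|v\|_2+\|\theta\|_4$, we deduce
\begin{equation}\label{vort}
\|\theta(\tau)\|_2+\Big(\nu\int_0^\tau\|\nabla\theta\|_2^2\Big)^{1/2}+\|v(\tau)\|_\infty\lesssim Y(\tau).
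\end{equation}

We now write the equation as $\partial_\tau\theta=\mathcal L\theta-S_\sigma\cdot\nabla\Gamma+\mathcal N$, with
\[
\mathcal N=\dv\Big(\nu\nabla\theta+G-(v+b+V_\tau-V)\theta-v(\Gamma_\tau-\Gamma)-(b\Gamma_\tau-S_\sigma\Gamma)\Big).
\]
The differences $\Gamma_\tau-\Gamma$ and $V_\tau-V$ are $O(\nu\tau)=O(\sqrt\nu)$ in each Schwartz seminorm. By \eqref{hyp} and \eqref{vort},
\begin{equation}\label{N}
\int_{\max(\tau-1,0)}^\tau\|\mathcal N\|_H\lesssim\big(Y(\tau)+\sqrt\nu\big)Y(\tau).
\end{equation}
We have $\|e^{\tau\mathcal L}\|\lesssim e^{2\gamma\tau}$. As long as $Y\le1/n$, Duhamel's formula shows that $Z=\sup_{s\le\tau}e^{-4\gamma s}Y(s)$ satisfies $Z\lesssim\beta+Z/n$. Hence
\begin{equation}\label{crude}
Y(\tau)\lesssim\beta e^{4\gamma\tau}\qquad\text{as long as }Y(\tau)\le1/n .
\end{equation}
With \eqref{vort}, this proves the first assertion.

We turn to the second one. Write $a(\tau)=a(\theta(\tau))$. By \eqref{receive}, \eqref{stable} and \eqref{N},
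\begin{equation}\label{split}
a'=\Lambda a+c_1\sigma+a(\mathcal N),\qquad\|\theta^s(\tau)\|_H\lesssim\beta e^{\gamma\tau}+(Y(\tau)+\sqrt\nu)Y(\tau).
\end{equation}
Set $\tau_0=n/\sqrt{\ln n}$. By \eqref{crude}, $Y(\tau_0)\le\sqrt\nu$. So $e^{-\Lambda\tau_0}a(\tau_0)$ differs from the expression in \eqref{trigger} by
\[
O\big(\beta e^{-2\gamma\tau_0}+\sqrt\nu\,\beta e^{2\gamma\tau_0}\big)=o\big(\beta e^{-n/\ln n}\big).
\]
It follows that $Y(\tau_0)\ge n\beta e^{\gamma\tau_0}$.

Let $\tau_*$ be the first time at which $Y=1/n$. It exists because $Y(\tau_1)\ge\beta e^{\gamma\tau_1}\ge1$, and $\tau_*>\tau_0$. The monotonicity of $e^{-\gamma\tau}Y$ gives, for $0\le\tau\le\tau_*$,
\[
Y(\tau)\le n^{-1}e^{\gamma(\tau-\tau_*)},\qquad\beta e^{\gamma\tau}\le n^{-2}e^{\gamma(\tau-\tau_*)} .
\]
We use \eqref{split}, integrating the equation for $a$ backwards from $\tau_*$. Since $\re\Lambda=2\gamma$, we get
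\[
\|\theta^s(\tau)\|_H+|a(\tau)-a(\tau_*)e^{\Lambda(\tau-\tau_*)}|\lesssim n^{-2}e^{\gamma(\tau-\tau_*)} .
\]
In particular $1/n=Y(\tau_*)\lesssim|a(\tau_*)|+n^{-2}$, so $|a(\tau_*)|\gtrsim1/n$. Finally, $\int(V_\tau^c)^2=0$, so \eqref{emit} gives
\[
Q(\tau)=c_2\overline{a(\tau)}+O\big(\|\theta^s\|_H+\sqrt\nu\,Y+Y^2\big).
\]
This is the required estimate on $[0,\tau_*]$, with $\eta=c_2\overline{a(\tau_*)}$. For $\tau<0$, it follows from $e^{-\gamma\tau_*}\le n^{-1/2}$.
\end{proof}

\subsection{Estimates on Laplace transforms}

We show that a front remains visible in the Laplace transform, whatever bounded behaviour follows it. We start with a standard consequence of Jensen's formula.

\begin{lemma}\label{lem:count}
Let $\varrho<1$, $B\ge1$ and $\delta\le1/2$. Let $f$ be holomorphic in the unit disc with $|f|\le1$ and $\max_{|z|\le\varrho}|f|\ge e^{-B}$. In any $\delta$-separated subset of $\{|z|\le\varrho\}$, all but at most $C_\varrho B$ points satisfy $|f|\ge\delta^{C_\varrho B}$.
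\end{lemma}

\begin{proof}
Let $|z_0|\le\varrho$ be such that $|f(z_0)|\ge e^{-B}$. Jensen's formula, after an automorphism sending $z_0$ to $0$, shows that $f$ has $J\le C_\varrho B$ zeros in the disc of radius $(1+\varrho)/2$. Divide $f$ by the Blaschke product of these zeros for that disc. The quotient has no zero there, is bounded by $1$, and has modulus at least $e^{-B}$ at $z_0$. By Harnack's inequality, its modulus is at least $e^{-C_\varrho B}$ for $|z|\le\varrho$. At most $J$ points of the set are at distance less than $\delta/2$ from a zero. At the other points, the Blaschke product has modulus at least $(\delta/4)^J$.
\end{proof}

\begin{proposition}\label{prop:laplace}
Let $n$ be large, and let $q:\R\to\C$ be measurable and satisfy
\[
|q(\tau)-e^{\bar\Lambda\tau}|\le n^{-1/2}e^{\gamma\tau}\quad(\tau\le0),\qquad|q(\tau)|\le n^5\quad(\tau\ge0).
\]
Set $\hat q(s)=\int_\R e^{-s\tau}q(\tau)d\tau$ for $0<\re s<\gamma$. Let $\ln n\le\kappa\le(\ln n)^7$, and let $N\le n^4$ be a positive integer. Then all but at most $\sqrt n$ of the numbers $\alpha\in[1,2)\cap N^{-1}\Z$ satisfy
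\[
|\hat q(\alpha\Lambda/\kappa)|\ge e^{-\sqrt n}.
\]
\end{proposition}

\begin{proof}
For $0<\re s\le3\gamma/4$, we have $|\hat q(s)|\lesssim n^5/\re s$. Set $L=(\ln n)^{2/3}$. By Fubini's theorem and the assumptions,
\begin{align*}
\frac1{i\sqrt\pi}\int_{\re s=\gamma/2}\hat q(s)e^{s^2-Ls}ds&=\int q(\tau)e^{-(\tau+L)^2/4}d\tau\\
&=2\sqrt\pi\,e^{\bar\Lambda^2-\bar\Lambda L}+O(n^{-1/2}+n^5e^{-L^2/5}).
\end{align*}
The modulus of the right-hand side is $n^{-o(1)}$. The part $|\im s|\ge L$ of the left-hand side is $O(n^5e^{-L^2})$. So there is $s_0$ with $\re s_0=\gamma/2$, $|\im s_0|\le L$ and $|\hat q(s_0)|\ge1/n$.

Fix an open disc $\mathcal D$ containing the segment $[\Lambda,2\Lambda]$, whose closure lies in $\{\re s>0\}$. The function $f=n^{-6}\hat q$ is bounded by $1$ on the strip $c/\kappa\le\re s\le3\gamma/4$, with $c$ small and fixed.

We join $s_0$ to the centre of $\kappa^{-1}\mathcal D$ by a chain of discs. We first use $O(L)$ discs of fixed radius to move vertically, then $O(\ln\kappa)$ discs with geometrically decreasing radii. We choose them so that each disc is contained in the triple of the next one, the quadruple of each disc lies in the strip, and the last one lies in the concentric half of $\kappa^{-1}\mathcal D$. By Hadamard's three circles theorem, $-\ln\sup|f|$ is multiplied by at most a constant from one disc to the next. On the last disc, we thus have $\sup|f|\ge e^{-B}$ with $B=C^L\ln n=n^{o(1)}$.

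We conclude with Lemma \ref{lem:count} in $\kappa^{-1}\mathcal D$, with $\delta=cn^{-4}$.
\end{proof}

\section{Application to the Navier--Stokes equation}

\subsection{The initial datum}

Set $N_n=2n^3+1$, $d_1=1$, $d_{n+1}=N_nd_n$, and for $n\ge3$,
\[
\lambda_n=(\ln n)^{6n},\qquad\ell_n=\sqrt{\frac{e^n}{\lambda_n}},\qquad r_n=e^{2n},\qquad\rho_n=\frac{d_n}{n^2},\qquad t_n=\frac{n(\ln n)^2}{\lambda_n}.
\]
The vortices of level $n$ will have spacing $d_n$, vorticity $\lambda_n$, size $\ell_n$ and Reynolds number $e^n$. They will stay within distance $r_n$ of their centres and be isolated at the scale $\rho_n$. We use repeatedly that, for each fixed $C$ and for $n$ large,
\begin{equation}\label{scales}
e^{Cn}\le\lambda_n,\qquad\lambda_n^C\le\rho_n,\qquad\ln\rho_n\sim3n\ln n,\qquad\lambda_{n+1}/\lambda_n\sim(\ln n)^6 .
\end{equation}

We fix a large integer $n_0$ and let $M>n_0$. No constant below depends on $n_0$ or $M$.

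The \emph{level} of a point $x\in d_{n_0}\Z^2$ is the largest $n\le M$ such that $x\in d_n\Z^2$. A point of level $n$ is called a \emph{site} if, for each $k$ with $n<k\le M$, its distance to $d_k\Z^2$ is at least $16\rho_k$. The proportion of the points of $d_n\Z^2$ that are not sites of level $n$ is
\begin{equation}\label{lost}
O\Big(\sum_{k>n}\rho_k^2d_k^{-2}\Big)=O(n^{-3}).
\end{equation}
We enumerate the sites as $(x_j)$. If $x_j$ has level $k$, we set $D_j=B(x_j,\rho_k)$, and $sD_j=B(x_j,s\rho_k)$. The discs $8D_j$ are pairwise disjoint. We let $\alpha_j\in[1,2)$ be $1$ plus the fractional part of the first coordinate of $x_j/d_{k+1}$. We also set
\[
m_n=\frac{n^3e^{2n}t_n}{\rho_n^3},\qquad\beta_n=\frac{nm_n}{\lambda_n\rho_n}.
\]

Writing $k$ for the level of $x_j$, we define
\begin{align*}
u_0^{M,-}(x)&=\sum_j\alpha_j\lambda_k\ell_k\,V\Big(\frac{x-x_j}{\ell_k}\Big),\\
u_0^{M,+}(x)&=u_0^{M,-}(x)+\beta_M\sum_{x_j\text{ of level }M}\alpha_j\lambda_M\ell_M\,v_0\Big(\frac{x-x_j}{\ell_M}\Big).
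\end{align*}
These fields are smooth and $d_{M+1}$-periodic. We call $u^{M,\pm}$ the corresponding global smooth periodic solutions of \eqref{NS}. Until Subsection \ref{subsec:prop}, $u$ is either of them and $\omega=\curl u$.

Let $w_j(t)$ be the heat flow of the $j$-th term of $u_0^{M,-}$. We have $\|w_j(0)\|_1\lesssim e^k\ell_k\le1$. So, for $t\le1$,
\begin{equation}\label{heat}
\|\nabla w_j\|_\infty\lesssim\min(\lambda_k,t^{-3/2}),\qquad|w_j|+|\nabla w_j|\lesssim e^{-c|x-x_j|^2/t}\quad\text{outside }D_j .
\end{equation}

\subsection{Confinement of the vorticity}

Set
\[
\mathcal F=\R^2\setminus\bigcup_j2D_j,\qquad m(t)=\sup_{[0,t]\times\mathcal F}|u| .
\]
Let $\mathcal O(t,x)$ be the kernel of $e^{t\Delta}\mathbb P\dv$, where $\mathbb P$ is the Leray projection. We recall the classical bounds
\[
|\mathcal O(t,x)|\lesssim(|x|+\sqrt t)^{-3},\qquad|\mathcal O(t,x)-\mathcal O(0,x)|\lesssim e^{-c/t}|x|^{-3}\quad(|x|\ge1,\ t\le1).
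\]
Away from the support of a symmetric matrix field $R$, $\mathcal O(0)*R$ is the gradient of the pressure $(-\Delta)^{-1}\dv\dv R$. In complex notation, this reads
\begin{equation}\label{far}
-(\mathcal O(0)*R)^*(\zeta)=\frac1\pi\int\frac{R^c(y)}{(\zeta-y)^3}dy .
\end{equation}

Since $w_j$ is a radial vortex, $\dv(w_j\otimes w_j)$ is a gradient. Duhamel's formula and \eqref{heat} give, on $\mathcal F$,
\begin{equation}\label{duh}
u(t)=-\int_0^t\mathcal O(t-s)*R(s)\,ds+O(e^{-c/t}),\qquad R=u\otimes u-\sum_j\mathbf 1_{D_j}w_j\otimes w_j .
\end{equation}
If $x$ lies outside the discs $2D_j$ of level $k$, then the sum of $|x-x_j|^{-i}$ over the sites of level $k$ is $O(\rho_k^{-i})$ for $i=3,4$. Hence
\begin{equation}\label{mbound}
m(t)\lesssim e^{-c/t}+t\sum_k\rho_k^{-3}\sup_{\substack{s\le t\\x_j\text{ of level }k}}\|R(s)\|_{L^1(D_j)}+\sqrt t\sup_{\substack{s\le t\\x\notin\cup D_j}}|u(s,x)|^2 .
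\end{equation}

We define the \emph{external field} $h_j$ of the site $x_j$ by the Cauchy integral
\[
h_j^*(t,z)=\frac1{2\pi i}\oint_{\partial(4D_j)}\frac{u^*(t,\zeta)}{\zeta-z}d\zeta .
\]
It is divergence-free, and if $x_j$ has level $k$,
\begin{equation}\label{hbound}
|\nabla^ih_j|\lesssim m(t)\rho_k^{-i}\qquad\text{on }3D_j,\quad i=0,1,2 .
\end{equation}

A quantity attached to a site of level $k$ is called \emph{negligible} if it is $O(e^{-ck^2-c/t})$. This property is stable under multiplication by fixed powers of $\rho_k$, $\lambda_k$ and $1/t$.

\begin{proposition}\label{prop:conf}
There is $T_0>0$ such that for $t\le T_0$ we have $m(t)\le1$, and $|\omega|\le1$ outside the discs $B(x_j,r_k)$. Moreover, for each site $x_j$ of level $k$, there is a smooth function $\omega_j(t)$ with zero mean, supported in $B(x_j,2r_k)$ and equal to $\mathbf 1_{D_j}\omega$ at $t=0$, with the following properties.
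\begin{enumerate}
\item The functions $\omega-\omega_j$ and $u-K*\omega_j-h_j$ are negligible on $3D_j$.
\item We have
\begin{gather*}
\|\omega_j\|_1\lesssim e^k,\qquad\|\omega_j\|_\infty\lesssim\min(\lambda_k,e^k/t),\qquad\|K*\omega_j\|_2^2\lesssim k^2e^{2k},\\
|K*\omega_j(x)|\lesssim e^{3k}|x-x_j|^{-2}\qquad\text{for }|x-x_j|\ge4r_k .
\end{gather*}
\item We have $\partial_t\omega_j+(K*\omega_j+h_j)\cdot\nabla\omega_j=\Delta\omega_j+\dv G_j$, where $\|G_j\|_2+\|G_j\|_4$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
We use a continuity argument with the assumptions
\begin{equation}\label{boot}
m(t)\le1,\qquad|u(t)|\le ke^k/\sqrt t\quad\text{on each disc }8D_j\text{ of level }k .
\end{equation}
They hold for small $t$, since $u$ is smooth and periodic and $m(0)=0$.

\emph{A barrier.} For $A\ge1$, set
\[
\phi(x)=-A+\sum_j\Big[(A+2k^2)\chi\Big(\frac{x-x_j}{r_k}\Big)-k^2\chi\Big(\frac{x-x_j}{8\rho_k}\Big)\Big].
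\]
Since $r_k=e^{2k}$, \eqref{boot} gives $|u\cdot\nabla\phi|\lesssim A/\sqrt t$. We also have $|\nabla\phi|^2+|\Delta\phi|\lesssim A^2$. So $\exp(\phi+CA\sqrt t+CA^2t)$ is a supersolution for $\partial_t+u\cdot\nabla-\Delta$. It dominates $|\omega|$ at $t=0$, because $e^{k^2}\gg\lambda_k$.

We apply the maximum principle up to time $t$ with $A=c/t$ and $c$ small. We get that $|\omega|\le e^{-c'/t}$ outside the discs $B(x_j,r_k)$, and that $\omega$ is negligible on $4D_j\setminus B(x_j,r_k)$.

Let $\varpi_j$ solve the same linear equation on $\R^2$ with datum $\mathbf 1_{D_j}\omega(0)$. Removing the first bump of the site $x_j$ from $\phi$, the same argument shows that $\omega-\varpi_j$ is negligible on the whole of $4D_j$. Since the drift is divergence-free, we have
\[
\|\varpi_j\|_1\lesssim e^k,\qquad\|\varpi_j\|_\infty\lesssim\min(\lambda_k,e^k/t),
\]
by the maximum principle and Nash's estimate, see for instance \cite{CL}.

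\emph{The local vorticity.} Set $\chi_j=\chi((\cdot-x_j)/(2r_k))$. Then
\[
(\partial_t+u\cdot\nabla-\Delta)(\chi_j\omega)=(u\cdot\nabla\chi_j+\Delta\chi_j)\omega-2\dv(\omega\nabla\chi_j).
\]
On the right-hand side, $\omega$ only appears where it is negligible. In particular, $I_j=\int\chi_j\omega$, which vanishes at $t=0$, is negligible, and so is $I_j'$. We set
\[
\omega_j=\chi_j\omega-I_j\,\chi_j\Big/\!\int\chi_j .
\]

By the Cauchy--Pompeiu formula, $u=h_j+K*(\mathbf 1_{4D_j}\omega)$ in $4D_j$. This gives the first property.

For the third property, each error term is either the divergence of a negligible field or a negligible function, and is supported in $B(x_j,2r_k)$. The sum $f$ of the terms of the second type has zero mean, since $\omega_j$ has. We write it as $\dv\nabla\Delta^{-1}f$.

In the second property, the bounds on $\omega_j$ follow from those on $\varpi_j$. The decay follows from the support and the zero mean. Finally,
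\[
\|K*\omega_j\|_2^2=-\frac1{2\pi}\iint\ln|x-y|\,\omega_j(x)\omega_j(y)\lesssim e^{2k}\ln(r_k/\ell_k)\lesssim k^2e^{2k},
\]
where we used the $L^\infty$ bound in the region $|x-y|\le\ell_k$.

\emph{Improvement of \eqref{boot}.} We have $\|K*\omega_j\|_\infty\lesssim(\|\omega_j\|_1\|\omega_j\|_\infty)^{1/2}\lesssim e^k/\sqrt t$. This improves the second assumption, since $k\ge n_0$ is large. We also have
\begin{equation}\label{active}
\|R\|_{L^1(D_j)}\lesssim k^2e^{2k}+\rho_k^2m^2,\qquad|u|\lesssim m+e^{3k}\rho_k^{-2}+e^{-c/t}\quad\text{on }2D_j\setminus D_j .
\end{equation}
So \eqref{mbound} gives $m(t)\lesssim\sqrt t$, which improves the first assumption for $t\le T_0$ small.
\end{proof}

We take $n_0$ large enough that $t_{n_0}\le T_0$.

\subsection{Estimates on the external field}

We first put each site in the form \eqref{one}. Let $x_j$ have level $k\le n\le M$, and assume that $m\le m_n$ on $[0,t]$, with $t\le t_n$. Let $X$ solve $\dot X=h_j(\cdot,X)$ with $X(0)=x_j$, so that $|X-x_j|\lesssim tm_n$. We use the time $\tau=\alpha_j\lambda_kt$ and set
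\[
\Omega(\tau,y)=\frac{\omega_j(t,X+\ell_ky)}{\alpha_j\lambda_k},\qquad\sigma(\tau)=\frac{\partial h_j^*(t,X)}{\alpha_j\lambda_k},\qquad\nu=\frac{e^{-k}}{\alpha_j},\qquad\beta=\frac{nm_n}{\lambda_k\rho_k}.
\]
Then $\Omega$ solves \eqref{one} with
\[
b(\tau,y)=\frac{h_j(t,X+\ell_ky)-h_j(t,X)}{\alpha_j\lambda_k\ell_k}\qquad\text{for }|y|\le3r_k/\ell_k .
\]
Here $\epsilon=1$ if $u=u^{M,+}$ and $k=M$, and $\epsilon=0$ otherwise. We extend $b$ to $\R^2$ by multiplying its stream function, normalized to vanish at $0$, by $\chi(\ell_ky/(6r_k))$. By \eqref{hbound},
\[
|\sigma|\lesssim\frac\beta n,\qquad|b|\lesssim\frac\beta n\min\Big(|y|,\frac{r_k}{\ell_k}\Big),\qquad|b-S_\sigma|\lesssim\beta\frac{\ell_k}{r_k}|y|^2 .
\]
The rescaled error $G$ is $O(e^{-c/t_n})$, which is smaller than any negative power of $\rho_n$. By \eqref{scales}, the assumptions \eqref{hyp} hold. Moreover $\tau\le2\lambda_kt_k\le k^2$. So Proposition \ref{prop:one} applies, with $k$ in place of $n$.

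\begin{lemma}\label{lem:quiet}
In this situation, assume in addition that $\lambda_kt\le n$. Then
\[
|u-w_j|\le e^{Cn}m_n\quad\text{on }2D_j,\qquad\|R(t)\|_{L^1(D_j)}\le e^{Cn}m_n .
\]
\end{lemma}

\begin{proof}
We have $\tau\le2n$, so $\beta e^{4\gamma\tau}\le e^{-k}$. The first part of Proposition \ref{prop:one} gives
\[
|K*\omega_j-w_j(t,\cdot-X+x_j)|\lesssim\lambda_k\ell_k\beta e^{8\gamma n}\le e^{Cn}m_n .
\]
Undoing the translation costs $\lambda_k|X-x_j|\lesssim nm_n$, and $|h_j|\lesssim m_n$. This proves the first bound. The second one follows from $\|w_j\|_1\lesssim1$ and $\rho_k^2m_n\le1$.
\end{proof}

\begin{proposition}\label{prop:ambient}
For $n_0\le n\le M$, we have $m(t_n)\le m_n$. Moreover, for $t\le n/\lambda_n$ and $\zeta\in\mathcal F$,
\begin{equation}\label{repr}
u^*(t,\zeta)=\frac1\pi\int_0^t\sum_{x_j\text{ of level }>n}\ \int_{D_j}\frac{R^c(s,y)}{(\zeta-y)^3}\,dy\,ds+O(e^{-n}m_n).
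\end{equation}
\end{proposition}

\begin{proof}
Assume that $m\le m_n$ on $[0,t]$, with $t\le t_n$. We estimate the terms of \eqref{mbound}, using \eqref{scales}.

By \eqref{active}, the discs of level $k\ge n$ contribute at most
\[
Ct_n\big(n^2e^{2n}\rho_n^{-3}+m_n^2\big)\lesssim m_n/n .
\]
For $k<n$, we have $\lambda_kt_n\le n$, so Lemma \ref{lem:quiet} applies. These discs contribute at most $t_ne^{Cn}m_n\le e^{-n}m_n$. By \eqref{heat}, \eqref{active} and Lemma \ref{lem:quiet}, the last term of \eqref{mbound} is at most
\[
e^{Cn}\big(m_n^2+\rho_n^{-4}\big)\le e^{-n}m_n .
\]
Thus $m(t)\le m_n/2$, and the first claim follows by continuity.

When $t\le n/\lambda_n$, Lemma \ref{lem:quiet} also applies to the level $n$. So, in \eqref{duh}, everything but the discs of level $>n$ contributes $O(e^{-n}m_n)$. For these discs, we replace $\mathcal O(t-s)$ by $\mathcal O(0)$ and use \eqref{far}.
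\end{proof}

\subsection{Propagation from one level to the next}\label{subsec:prop}

In this subsection, $u=u^{M,+}$. For a site $x_j$ of level $n$, set
\[
q_j(t)=\int\big((K*\omega_j(t))^c\big)^2=\alpha_j^2e^{2n}Q_j(\alpha_j\lambda_nt),
\]
where $Q_j$ is the function $Q$ of the rescaled vortex. By Proposition \ref{prop:conf}, $|Q_j|\lesssim n^2$ for all $t\le T_0$. We say that the site is \emph{active} if $Q_j$ has an $n$-front, with $\tau_1=\alpha_j\lambda_nt_n$.

By Proposition \ref{prop:ambient}, the rescaling of the previous subsection is valid on $[0,t_n]$, with $k=n$ and $\beta=\beta_n$. Since $\ln(1/\beta_n)\sim12n\ln n$, we have $e^{-\gamma\tau_1}\le\beta_n\le e^{-n}$. So the site is active as soon as \eqref{trigger} holds. In particular, all the sites of level $M$ are active, because for them $\epsilon=1$ and $|\sigma|\lesssim\beta_M/M$.

\begin{proposition}\label{prop:step}
Let $n_0\le n<M$, and let $x_i$ be an active site of level $n+1$. In the square of side $d_{n+1}$ centred at $x_i$, at most $2nN_n$ sites of level $n$ are not active.
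\end{proposition}

\begin{proof}
Set $d=d_{n+1}$ and $t'=n/\lambda_n$. We have $t_{n+1}\le t'\le t_n$.

\emph{The field received by a site.} On $D_i$ and for $t\le t'$, we have $u=K*\omega_i+O(m_n)$. By Proposition \ref{prop:conf},
\[
\int|y-x_i|\,|K*\omega_i|^2\le e^{Cn},\qquad\int_{\R^2\setminus D_i}|K*\omega_i|^2\le e^{Cn}\rho_n^{-2}.
\]
The same bounds hold for $w_i$, and $\int_{D_i}(w_i^c)^2=0$. Hence, for $\zeta\notin2D_i$,
\[
\int_{D_i}\frac{R^c(t,y)}{(\zeta-y)^3}dy=\frac{q_i(t)}{(\zeta-x_i)^3}+O(e^{Cn}\rho_n^{-4}).
\]
So \eqref{repr} reads $u^*(t,\zeta)=\int_0^tg(s,\zeta)ds+O(e^{-n}m_n)$ on $\mathcal F$, where
\[
\pi g(t,\zeta)=\frac{q_i(t)}{(\zeta-x_i)^3}+\sum_{\substack{x_j\text{ of level }>n\\j\ne i}}\int_{D_j}\frac{R^c(t,y)}{(\zeta-y)^3}dy .
\]
For the sites in the last sum, the discs $2D_j$ do not meet $\mathcal B=B(x_i,9d/10)$. Therefore, for $\alpha\in[1,2)$, the function
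\[
F_\alpha(\zeta)=(\zeta-x_i)^4\int_0^{t'}e^{-\alpha\lambda_n\Lambda t}\,\partial_\zeta g(t,\zeta)\,dt
\]
is holomorphic in $\mathcal B$. By \eqref{active} and $d\le n^C\rho_n$,
\begin{equation}\label{F}
\sup_{\mathcal B}|F_\alpha|\le n^C\frac{e^{2n}}{\lambda_n},\qquad F_\alpha(x_i)=-\frac3\pi\int_0^{t'}e^{-\alpha\lambda_n\Lambda t}q_i(t)\,dt .
\end{equation}

Let $x_j$ be a site of level $n$ in the square. The closure of $4D_j$ lies in $\mathcal B\setminus\{x_i\}$, where $g$ is holomorphic. The definition of $h_j$ then gives
\[
\partial h_j^*(t,X(t))=\int_0^t\partial_\zeta g(s,x_j)\,ds+O(e^{-n}m_n/\rho_n).
\]
Here we replaced $X(t)$ by $x_j$ thanks to \eqref{hbound}. We take $\tau'=\alpha_jn$ and integrate by parts in time. The boundary term is $O(e^{-2\gamma n}\beta_n)$, and we get
\begin{equation}\label{input}
\int_0^{\tau'}e^{-\Lambda\tau}\sigma(\tau)\,d\tau=\frac{F_{\alpha_j}(x_j)}{\alpha_j\lambda_n\Lambda(x_j-x_i)^4}+O(e^{-cn}\beta_n).
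\end{equation}

\emph{Most growth rates detect the front.} Let $\tau_*$ and $\eta$ be associated with the front of $Q_i$. Truncate $Q_i$ after the time $\alpha_i\lambda_{n+1}t'$, and set $q(\tau)=Q_i(\tau_*+\tau)/\eta$. Then $q$ satisfies the assumptions of Proposition \ref{prop:laplace} with $n+1$ in place of $n$. With $\kappa=\alpha_i\lambda_{n+1}/\lambda_n$, we have
\[
F_\alpha(x_i)=-\frac{3\alpha_ie^{2n+2}\eta}{\pi\lambda_{n+1}}\,e^{-\alpha\Lambda\tau_*/\kappa}\,\hat q(\alpha\Lambda/\kappa).
\]
Moreover, $\tau_*/\kappa\le\lambda_nt_{n+1}\lesssim n/(\ln n)^4$. So all but at most $n$ of the numbers $\alpha\in[1,2)\cap N_n^{-1}\Z$ satisfy
\[
|F_\alpha(x_i)|\ge e^{-Cn/(\ln n)^4}\,\frac{e^{2n}}{\lambda_n}.
\]
We call these numbers good. Each value of $\alpha$ corresponds to one column of $N_n$ points of $d_n\Z^2$ in the square. So at most $nN_n$ sites have a value $\alpha_j$ that is not good.

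\emph{Most positions detect the front.} Fix a good $\alpha$. We apply Lemma \ref{lem:count} to $F_\alpha$ in $\mathcal B$, normalized by the bound in \eqref{F}, with $B=Cn/(\ln n)^4$ and $\delta=1/N_n$. All but at most $n$ points $x$ of $d_n\Z^2$ in the square satisfy
\[
|F_\alpha(x)|\ge e^{-Cn/(\ln n)^3}\,\frac{e^{2n}}{\lambda_n}.
\]
Summing over the good values of $\alpha$, this excludes at most $nN_n$ other sites.

We have $\beta_n\le n^Ce^{2n}\lambda_n^{-2}d^{-4}$. So, for the remaining sites, \eqref{input} has modulus at least $\beta_ne^{-Cn/(\ln n)^3}$. This implies \eqref{trigger}, and these sites are active.
\end{proof}

\begin{corollary}\label{cor:half}
For $n_0\le n\le M$, at least half of the points of $d_n\Z^2$ in a period cell are active sites of level $n$.
\end{corollary}

\begin{proof}
Let $\pi_n$ be this proportion. We have $\pi_M=1$. Since $N_n$ is odd, the squares of side $d_{n+1}$ centred on $d_{n+1}\Z^2$ split $d_n\Z^2$ into groups of $N_n^2$ points. By Proposition \ref{prop:step} and \eqref{lost},
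\[
\pi_n\ge\pi_{n+1}-\frac{2n}{N_n}-\frac C{n^3}\ge\pi_{n+1}-\frac C{n^2}.
\]
We conclude since $n_0$ is large.
\end{proof}

\subsection{Conclusion}

We write $\langle f\rangle$ for the spatial average of a periodic function $f$. To tell the two solutions apart, we set $\phi_n(z)=z^2\chi(z/\rho_n)$ and
\[
J_n(u)=i\int\big((u^c)^2\partial^2\phi_n-(u^*)^2\bar\partial^2\phi_n\big),\qquad\Phi_n(u)=\int_0^{t_n}\min\big(1,|J_n(u(t))|\big)dt .
\]
The functional $\Phi_n$ is bounded, invariant under rotations, and continuous for locally uniform convergence. By \eqref{stress}, $J_n$ vanishes on radial vortices, whatever their centre.

Let $\tilde u^{M,\pm}$ be $u^{M,\pm}$ translated by a random vector, uniformly distributed in a period cell.

\begin{lemma}\label{lem:minus}
For $n_0\le n\le M$, we have $\E\,\Phi_n(\tilde u^{M,-})\lesssim\rho_n^2e^{-c/t_n}$.
\end{lemma}

\begin{proof}
Set $w=\sum_jw_j$, $f=u^{M,-}-w$ and $W=\sum_{i\ne j}w_i\otimes w_j$. Then $f(0)=0$ and
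\[
\partial_tf+\mathbb P\big(u^{M,-}\cdot\nabla f+f\cdot\nabla w\big)-\Delta f=-\mathbb P\dv W .
\]
On a disc $D_j$ of level $k$, \eqref{heat} gives $\sum_{i\ne j}|w_i|\lesssim e^{-c\rho_k^2/t}$, while $|w_j|\lesssim\lambda_k$. Outside these discs, $\sum_i|w_i|\lesssim e^{-c/t}$. So $\|W\|_\infty\lesssim e^{-c/t}$. We also have $\|\nabla w\|_\infty\lesssim t^{-3/2}$. The energy estimate on the torus gives
\[
\langle|f(t)|^2\rangle\lesssim\int_0^t\exp\Big(2\int_s^t\|\nabla w\|_\infty\Big)\|W(s)\|_\infty^2\,ds\lesssim\int_0^te^{C/\sqrt s-c/s}ds\lesssim e^{-c'/t}.
\]
We expand the quadratic form $J_n$ and use that it vanishes on the translates of each $w_j$. Since $\langle|w|^2\rangle\lesssim\sum_ke^{2k}d_k^{-2}\lesssim1$, we get
\[
\E|J_n(\tilde u^{M,-}(t))|\lesssim\rho_n^2\big\langle|W|+|f||w|+|f|^2\big\rangle\lesssim\rho_n^2e^{-c/t}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:plus}
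For $n_0\le n\le M$, we have $\E\,\Phi_n(\tilde u^{M,+})\gtrsim\lambda_n^{-1}d_n^{-2}$.
\end{lemma}

\begin{proof}
Let $x_j$ be an active site of level $n$, let $|x-x_j|\le1$ and $t\le t_n$. The second derivatives of $\phi_n$ are bounded, and $\phi_n=z^2$ on $B(0,\rho_n/2)$. By Propositions \ref{prop:conf} and \ref{prop:ambient},
\[
J_n\big(u^{M,+}(t,x+\cdot)\big)=2iq_j(t)+O(e^{Cn}\rho_n^{-2}).
\]
For $\tau\in[\tau_*-1,\tau_*]$, Definition \ref{def:front} gives $|q_j|\gtrsim n^{-2}e^{2n}$. So $|J_n|\ge1$ during a time at least $1/(2\lambda_n)$. By Corollary \ref{cor:half}, the points $x$ concerned fill a proportion at least $d_n^{-2}$ of the period cell.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{The initial law.} The fields $u_0^{M,-}$ and $u_0^{M+1,-}$ coincide at distance more than $17\rho_{M+1}$ from $d_{M+1}\Z^2$. So, on any fixed ball and for $M$ large, the laws of $\tilde u^{M,-}(0)$ and $\tilde u^{M+1,-}(0)$ are at distance $O(M^{-4})$ in total variation. They converge locally to a translation invariant law on smooth divergence-free fields.

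The fields $u_0^{M,+}$ and $u_0^{M,-}$ coincide at distance more than $1$ from $d_M\Z^2$. So $\tilde u^{M,+}(0)$ has the same limit. By \eqref{scales}, for all $i$ and $q$,
\[
\langle|\nabla^iu_0^{M,\pm}|^q\rangle\le C_{i,q}\sum_{k\ge n_0}(\lambda_k\ell_k^{1-i})^q\,d_k^{-2}<\infty .
\]
These bounds pass to the limit.

\emph{The solutions.} By Proposition \ref{prop:conf}, on $[0,T_0]$,
\[
|u^{M,\pm}|+|\curl u^{M,\pm}|\lesssim1+\sum_j\lambda_k\mathbf 1_{B(x_j,4r_k)} .
\]
The series $\sum_k\lambda_k^qr_k^2d_k^{-2}$ converges for each $q$. The constants in the Calder\'on--Zygmund inequalities do not depend on the period. So, choosing the pressure with zero mean, the averages of $|u|^q$, $|\nabla u|^q$, $|p|^q$ and $|\nabla p|^q$ are bounded uniformly in $M$ and in $t\le T_0$. The enstrophy identity bounds $\int_0^{T_0}\langle|\nabla^2u|^2\rangle$. Duhamel's formula gives $\langle|u(t)-u(s)|^q\rangle\le C_q|t-s|^{q/2}$.

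By Kolmogorov's criterion, the laws of the randomly translated pairs $(u,p)$ are tight in $C([0,T_0]\times\R^2)\times H^{-1}_{\rm loc}((0,T_0)\times\R^2)$. For each sign, let $(u^\pm,p^\pm)$ be a limit point. The equation and the invariance under translations pass to the limit, and so do the bounds, by lower semicontinuity. Thus $(u^\pm,p^\pm)$ are homogeneous solutions on $[0,T_0]$ with the same initial law.

\emph{The two laws differ.} By Lemmas \ref{lem:minus} and \ref{lem:plus}, for all $n\ge n_0$,
\[
\E\,\Phi_n(u^-)\lesssim\rho_n^2e^{-c/t_n},\qquad\E\,\Phi_n(u^+)\gtrsim\lambda_n^{-1}d_n^{-2}.
\]
We have $1/t_n\ge e^n$, while $\rho_n$, $\lambda_n$ and $d_n$ are $e^{O(n\ln n)}$. Hence $\E\,\Phi_n(u^-)<\E\,\Phi_n(u^+)$ for all large $n$. For each such $n$, the laws of $|J_n(u^-(t))|$ and $|J_n(u^+(t))|$ differ for some $t\in(0,t_n]$.

We now apply to both solutions an independent uniform rotation. This makes their laws invariant under rotations and does not change $|J_n|$. Finally, the scaling $u\mapsto\varepsilon u(\varepsilon^2t,\varepsilon x)$, with $\varepsilon^2=T_0/T$, gives solutions on $[0,T]$.
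\end{proof}

\end{document}
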